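\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem*{Definitionx}{Definition}
\newtheorem{Question}[Definition]{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Non-degeneration in large characteristic]
{The Fr\"olicher Spectral Sequence in Exponentially Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For smooth projective varieties of given dimension and degree, the
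Fr\"olicher spectral sequence degenerates in all but finitely many
characteristics. We show that the exceptional characteristics can be
exponentially large. For every $m\geq1$ and every large prime $p$ we
construct a smooth variety of dimension $24m-2$ in characteristic $p$,
with very ample canonical class and canonical volume at most
$(\log p)^{C(m)}$, whose differential $d_m$ is non-zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

How large can the characteristic be if a variety with small invariants
violates Hodge theory? Liedtke \cite{Li} studied this for the smallest
surfaces of general type. He proved that a numerical Godeaux surface
with non-reduced Picard scheme has characteristic $p\leq5$. For $p=5$,
the Fr\"olicher (or Hodge-to-de Rham) spectral sequence
$$
 E_1^{i,j}\,=\,H^j(X,\Omega_X^i)\ \Longrightarrow\ H^{i+j}_{\rm dR}(X)
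$$
of such a surface fails to degenerate exactly when ${\rm Pic}^0$ is
$\alpha_5$. We consider the question for arbitrary invariants.

\begin{Definitionx}
A prime $p$ is {\em exceptional} for $(n,d)$ if in characteristic $p$
there is a smooth projective variety of dimension $n$ and degree at most
$d$ whose Fr\"olicher spectral sequence does not degenerate at $E_1$.
\end{Definitionx}

Smooth varieties of given dimension and degree form a bounded family
over $\ZZ$, so only finitely many primes are exceptional. This argument
gives no estimate, and it is natural to expect a bound that is
polynomial in $d$. Indeed, in the familiar counterexamples to
degeneration \cite{Mu1,Il,ABM,Pe} the prime $p$ is visible in the
geometry, for instance as the degree of a cover or in the order of a
group scheme. Polynomial bounds also occur in related problems. Lewko
\cite{Le} proved that the Szemer\'edi--Trotter theorem for $a$ points
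and $b$ lines holds as soon as $p^3\geq ab$, see also \cite{MX}. Kweon
and Venkatesh \cite{KV} conjectured a polynomial bound for the torsion
primes of $\ell$-adic cohomology.

For the degeneration theorem there is no polynomial bound.

\begin{Theoremx}
For every $n\geq22$ there is a constant $C$ such that all primes $p$
with
$$
 C\,\leq\,p\,\leq\,\exp(d^{1/C})
$$
are exceptional for $(n,d)$.
\end{Theoremx}

In particular, degeneration cannot be proved by an argument that works
over every field in which the integers up to a polynomial in $d$ are
invertible.

Cheng \cite{Ch} recently showed that non-zero differentials occur on
arbitrarily late pages. Our main result says that this too happens in
exponentially large characteristic, on every page, and for canonically
polarised varieties.

\begin{Theoremx}
Let $m\geq1$ and $n\geq24m-2$. There is a constant $C=C(m,n)$ such that
over every algebraically closed field of characteristic $p\geq C$ there
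is a smooth projective variety $X$ of dimension $n$ with $K_X$ very
ample,
$$
 K_X^n\,\leq\,(\log p)^C \qquad\mbox{and}\qquad d_m\,\neq\,0.
$$
\end{Theoremx}

By Deligne and Illusie \cite{DI}, these varieties do not lift modulo
$p^2$.
\medskip

The proof has three parts. In Section \ref{isogenies} we write an
isogeny of supersingular elliptic curves of inseparable degree $p$ as
the difference of two chains of $O(\log p)$ isogenies of degree $2$.
Thus $\alpha_p$ is again the source of the pathology, but it is encoded
by a configuration of logarithmic size. In Section \ref{lefschetz} we
realise such configurations inside a rational variety. Its Lefschetz
operator is then not strictly compatible with the Hodge filtration.
Selberg's theorem on expansion in $\SL_2(\FF_p)$ lets us prescribe this
operator modulo $p$ while keeping the degree small. In Section
\ref{join} we turn the lack of strictness into a non-zero differential
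on a linear section of a ruled join.

Some of these ideas have precedents. Blowing up graphs of morphisms is a
known way to obstruct liftings \cite{AZ}. Linear sections of joins were
used in \cite{SV,CT} to construct fundamental groups. Bragg \cite{Br}
obtained non-degenerate logarithmic spectral sequences from divisor
classes on supersingular K3 surfaces. The main point of Section
\ref{join} is to remove the logarithmic poles. Finally, our result is
similar in spirit to Williamson's torsion explosion for singular
Schubert varieties of growing dimension \cite{Wi}.

Our method does not reach surfaces, and it says nothing about Picard
schemes. We also prove no upper bound for exceptional primes, cf.
Question \ref{question}.

\section{Conventions and estimates}

In this section we fix notation and check that the standard
constructions we use increase degrees only polynomially.
\medskip

We fix $m\geq1$ and work over an algebraically closed field $k$ of
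characteristic $p$, with $p$ sufficiently large. A positive integer
depending on $p$ is called {\em small} if it is at most $(\log p)^C$,
where $C$ depends only on $m$ (and on $n$ in Section \ref{examples}).
Since $p$ is large, small integers are invertible in $k$.

Let $X$ be smooth and projective of dimension $n$. We write $H^j(X)$ for
de Rham cohomology, $F^\bullet$ for the Hodge filtration and $\int$ for
the trace. A divisor is identified with its class in $F^1H^2$. The
filtration is multiplicative and $F^{n+1}=0$. If the Fr\"olicher
spectral sequence degenerates at $E_1$, then $F^iH^j$ is the annihilator
of $F^{n+1-i}H^{2n-j}$.

Let $\tilde X$ be the blow-up of $X$ along a smooth subscheme $S$ of
codimension $c$. Let $\iota:D\to\tilde X$ be the exceptional divisor and
put $\zeta=-D|_D$. Then $\iota^*\iota_*=-\zeta$, and
\begin{equation}\label{blowup}
 H^*(\tilde X)\,=\,H^*(X)\,\oplus\,
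 \bigoplus_{i=0}^{c-2}\iota_*\bigl(\zeta^i\cdot H^*(S)\bigr)
\end{equation}
as filtered vector spaces. The $i$-th summand is a copy of $H^*(S)$,
shifted by $2i+2$ in degree and by $i+1$ in filtration. The same formula
holds in Hodge cohomology, see \cite{Ma} and \cite[Chapitre IV]{Gr}.
Hence degeneration passes from $X$ and $S$ to $\tilde X$.

\begin{Lemma}\label{estimates}
Let $H$ be very ample on $X$ with $H^n\leq\delta$, where $\delta\geq2$.
\begin{enumerate}
\item If $S$ is smooth of total degree at most $\delta$ and $e>\delta$,
 then $eH-D$ is very ample on $\tilde X$, of degree at most
 $e^n\delta$.
\item The divisors $K_X+(n+1)H$ and $(n+1)\delta H-K_X$ are globally
 generated.
\item There is a constant $c(n)$ such that $H^j(X,\Omega_X^i(-eH))=0$
 for all $i$, all $j<n$ and all $e\geq\delta^{c(n)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A smooth projective variety of degree at most $\delta$ is cut out, as a
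scheme, by forms of degree $\delta$ \cite[proof of Theorem 1]{Mu2}.
Multiplying equations extends this to disjoint unions. So $\delta H-D$
is globally generated, and together with $H$ it embeds $\tilde X$ into a
product of projective spaces. This gives (1).

After a general projection we may assume $X\subset\PP^{2n+1}$. The
bundle of first jets of $H$ and the conormal bundle twisted by
$\delta H$ are globally generated. Their determinants are $K_X+(n+1)H$
and $(n+1)(\delta-2)H-K_X$, which gives (2).

By Serre duality, (3) follows from a polynomial bound for the
Castelnuovo--Mumford regularity of the sheaves $\Omega^i_X$. Put
$R=k[x_0,\dots,x_{2n+1}]$. By the Koszul complex and the conormal
sequence, $\Omega_X^i(i+1)$ is the sheaf of a graded $R$-module $M$ with
$g\leq2^{2n+2}$ generators of degree $0$ and relations of degree at most
$\delta$. The square-zero extension $R\oplus M(-1)$ is the quotient of a
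polynomial ring in $v=2n+2+g$ variables by an ideal generated in degree
at most $\delta+1$. In every characteristic, such an ideal has
regularity at most $(2\delta+2)^{2^{v-2}}$ by \cite{CS}. This also
bounds the regularity of $M$.
\end{proof}

Now let $D\subset X$ be any smooth divisor, possibly empty. We denote by
$H^j_{[a,b]}(X,D)$ the hypercohomology of the complex
$$
 \Omega_X^a(\log D)\,\to\,\cdots\,\to\,\Omega_X^b(\log D)
$$
placed in degrees $a,\dots,b$. We omit $D$ if it is empty. If the
Fr\"olicher spectral sequence degenerates at $E_1$, then
$H^j_{[a,b]}(X)=F^aH^j/F^{b+1}H^j$. In general, Serre duality and
induction on $b-a$ show that wedge product and trace make
$H^j_{[a,b]}(X)$ dual to $H^{2n-j}_{[n-b,n-a]}(X)$. By the construction
of the spectral sequence, $d_m$ is non-zero on $E_m^{a,j-a}$ if and only
if
\begin{equation}\label{criterion}
 \mbox{some class in $H^j_{[a,a]}(X)$ lifts to $H^j_{[a,a+m-1]}(X)$,
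 but not to $H^j_{[a,a+m]}(X)$.}
\end{equation}

We need the weak Lefschetz theorem in a form that does not assume
ampleness.

\begin{Lemma}\label{weak}
Let $N$ be a divisor on $X$ such that
\begin{equation}\label{vanishing}
 H^j(X,\Omega_X^i(\log D)(-eN))\,=\,0
 \quad\mbox{ for }i+j<\dim X\mbox{ and }e\geq1.
\end{equation}
Let $X'\in|N|$ be smooth and transversal to $D$, and put $D'=D\cap X'$.
Then $(X',D',N)$ satisfies \eqref{vanishing}. Moreover,
$H^j_{[a,b]}(X,D)\to H^j_{[a,b]}(X',D')$ is bijective for $j<\dim X'$.
\end{Lemma}

\begin{proof}
We use the exact sequences
\begin{gather*}
 0\to\Omega^i_X(\log D)(-N)\to\Omega^i_X(\log D)\to
 \Omega^i_X(\log D)|_{X'}\to0,\\
 0\to\Omega^{i-1}_{X'}(\log D')(-N)\to\Omega^i_X(\log D)|_{X'}\to
 \Omega^i_{X'}(\log D')\to0.
\end{gather*}
Twisted by $-eN$, they give the first assertion by induction on $i$.
Untwisted, they then show that restriction on $H^j_{[i,i]}$ is bijective
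for $j<\dim X'$ and injective for $j=\dim X'$. In other words, its cone
has no cohomology in degrees less than $\dim X'$. This property is
stable under extensions.
\end{proof}

\section{Supersingular elliptic curves}\label{isogenies}

In this section we attach bilinear forms to graphs of isogenies. We find
a small graph whose form is incompatible with the Hodge filtration in a
precise sense. Then we show that after subdividing the graph, this can
be achieved with very little control over the coefficients.

\begin{Lemma}\label{cycle}
For $p\geq17$ there are a supersingular elliptic curve $E$, an integer
$2\leq s\leq2\log_2p$, and an endomorphism $\gamma$ of $E$ of degree
$4^s$, such that on $H^1(E)$
$$
 2^{-s}\gamma^*\,=\,1+\nu,\qquad\mbox{ where }\quad
 \ker\nu\,=\,{\rm im}\,\nu\,=\,F^1.
$$
\end{Lemma}

\begin{proof}
Fix a supersingular $E$ and choose $s$ with $p^2/8\leq2^s<p^2/4$. Let
$E'$ run through representatives of the isomorphism classes of
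supersingular curves. There are at most $p/12+2$ of them
\cite[Theorem V.4.1]{Si}. The curve $E$ has $2^{s+1}-1$ subgroups of
order $2^s$. Counting signs, we obtain at least $2^{s+1}\geq p^2/4$
isogenies $E\to E'$ of degree $2^s$.

Let $\Lambda={\rm Hom}(E,E')$, and let $\Lambda_0\supset p\Lambda$ be
the subgroup of homomorphisms with zero differential. Since $E$ is
supersingular, $\Lambda_0$ consists precisely of the elements whose
degree is divisible by $p$. So the zeros of the quadratic form $\deg$ on
$\Lambda/p\Lambda$ form a subspace, which must be its radical. Hence
$\deg$ induces an anisotropic form on $\Lambda/\Lambda_0$. Such a form
has rank at most $2$ and takes each value at most $p+1$ times.

As $(p/12+2)(p+1)<p^2/4$, there are distinct isogenies
$\psi_1,\psi_2:E\to E'$ of degree $2^s$ with
$\psi_1-\psi_2\in\Lambda_0$. We have
$0<\deg(\psi_1-\psi_2)\leq4\cdot2^s<p^2$. Put
$\gamma=\hat\psi_2\psi_1$. Then the degree of
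$\gamma-2^s=\hat\psi_2(\psi_1-\psi_2)$ is divisible by $p$ exactly once.
Thus $\gamma-2^s$ is the relative Frobenius followed by an isogeny of
degree prime to $p$. On de Rham cohomology, Frobenius has kernel $F^1$.
Its image is $F^1$ because $E$ is supersingular.
\end{proof}

For a product $A=E_1\times\dots\times E_m$ of elliptic curves we put
$$
 V(A)\,=\,H^1(E_1)\otimes\dots\otimes H^1(E_m)\,\subset\,H^m(A),
 \qquad \pair{\alpha}{\beta}\,=\,\int_A\alpha\beta.
$$
This pairing is perfect and $(-1)^m$-symmetric, and $F^i$ is the
annihilator of $F^{m+1-i}$. A {\em step} $\varphi:A\to A'$ is a product
of $m$ isogenies of degree $4$. It induces a filtered isometry
$2^{-m}\varphi^*:V(A')\to V(A)$. Multiplication by $2$ is a step, and it
induces the identity.

\begin{Definition}
A {\em network} is a finite simple graph with a product $A_v$ as above
for each vertex $v$, and with a step between $A_v$ and $A_w$, in one of
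the two directions, for each edge $vw$. We put $V_v=V(A_v)$, and write
$\tau_{vw}=\tau_{wv}^{-1}:V_w\to V_v$ for the resulting isometries.
Given {\em weights} $a_v\in\FF_p$ and $b_{vw}=b_{wv}\in\FF_p^\times$,
the {\em form} of the network is
$$
 Q(\alpha,\beta)\,=\,\sum_v a_v\pair{\alpha_v}{\beta_v}
 \,+\,\sum_{(v,w)}b_{vw}\pair{\alpha_v}{\tau_{vw}\beta_w}
$$
on $\bigoplus_vV_v$. The second sum runs over ordered pairs of adjacent
vertices.
\end{Definition}

\begin{Definition}\label{gap}
Let $\VV$ be a finite direct sum of spaces $V(A)$. A $(-1)^m$-symmetric
form $Q$ on $\VV$ has a {\em gap} if there are $\alpha,\beta\in\VV$ and
$0\neq\alpha'\in F^m\VV$ with
$$
 Q(\alpha,F^1\VV)\,=\,Q(\beta,F^1\VV)\,=\,0,\qquad
 Q(\alpha,\beta)\,\neq\,0,\qquad Q(\alpha',\VV)\,=\,0.
$$
\end{Definition}

These conditions force $\alpha\notin F^1\VV$. By a {\em summand} of a
form we mean a summand in an orthogonal decomposition of filtered
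spaces. If a summand of $Q$ has a gap, then so does $Q$.

\begin{Proposition}\label{program}
There is a weighted network with $O(\log p)$ vertices and edges, and
without isolated vertices, whose form has a gap.
\end{Proposition}

\begin{proof}
Write the endomorphism $\gamma$ of Lemma \ref{cycle} as a composition of
$s$ isogenies of degree $4$. Use these on the $j$-th factor of $E^m$,
and multiplication by $2$ on the other factors. Doing so for
$j=1,\dots,m$ in turn, we obtain products $A_0,\dots,A_{ms}$ with
$A_{js}=E^m$, and isometries $\tau_i:V(A_{i-1})\to V(A_i)$ induced by
steps. They satisfy $\tau_{js}\cdots\tau_{(j-1)s+1}=1+\nu_j$, where
$\nu_j$ is $\nu$ acting on the $j$-th tensor factor.

For $x\in\bigoplus_{i=0}^{ms}V(A_i)$ and $1\leq i\leq ms$ put
$$
 \Phi_i(x)\,=\,
 \begin{cases}
  x_i-\tau_ix_{i-1}&\mbox{ if }s\nmid i,\\
  x_i-\tau_ix_{i-1}+x_{i-s}&\mbox{ if }s\mid i,
 \end{cases}
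 \qquad\mbox{ and }\qquad \Phi_0(x)\,=\,x_{ms}.
$$
Then $\Phi$ is an endomorphism of $\bigoplus V(A_i)$, and
$$
 Q\bigl((x,y),(x',y')\bigr)\,=\,\pair{\Phi x}{y'}+\pair{y}{\Phi x'}
$$
is the form of a network with $2ms+2$ vertices, each of valence between
$1$ and $3$, and with weights $a_v=0$ and $b_{vw}=\pm1$.

Put $e=(\Phi_i(x))_{i\geq1}$. Then $x\mapsto(x_0,e)$ is a filtered
automorphism, and $x_{ms}=\nu^{\otimes m}x_0+\Psi e$ for a filtered map
$\Psi$. Its adjoint $\Psi^\dagger$ is filtered too. Writing
$y=(y_0,y_+)$, we get
$$
 \pair{\Phi x}{y}\,=\,
 \pair{\nu^{\otimes m}x_0}{y_0}+\pair{e}{y_++\Psi^\dagger y_0}.
$$
Hence $Q$ has the summand
$\pair{\nu^{\otimes m}x_0}{y_0'}+\pair{y_0}{\nu^{\otimes m}x_0'}$ on
$V(E^m)\oplus V(E^m)$. The map $\nu^{\otimes m}$ has kernel $F^1$ and
image $F^m$. For any $\xi\notin F^1$, the vectors $\alpha=(\xi,0)$,
$\beta=(0,\xi)$ and $\alpha'=(\nu^{\otimes m}\xi,0)$ show that this
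summand has a gap.
\end{proof}

Geometry will not supply arbitrary weights. It will only offer a choice
between two values at each vertex, differing by
$\varepsilon=2^{-m}\in\FF_p$. To see that this suffices, put
$$
 T(a)\,=\,\begin{pmatrix}a&-1\\1&0\end{pmatrix},\qquad
 U(a)\,=\,\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
 \mbox{ so that }\quad T(a)=U(a)T(0).
$$

\begin{Lemma}\label{words}
There is a constant $C(m)$ with the following property. If
$r\geq C(m)\log p$ and $c_1,\dots,c_r\in\FF_p$ are arbitrary, then every
element of $\SL_2(\FF_p)$ is a product $T(a_1)\cdots T(a_r)$ with
$a_i\in\{c_i,c_i+\varepsilon\}$.
\end{Lemma}

\begin{proof}
Let $\SL_2(\FF_p)$ act on the Hilbert space of complex functions on the
group with sum zero. By Selberg's theorem \cite{Se},
\cite[Section 4.4]{Lu}, there is a $\delta>0$, independent of $p$, such
that every unit vector is moved by at least $\delta$ by $U(1)$ or by its
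transpose. Put $g=U(\varepsilon)$ and $g'=T(0)gT(0)^{-1}$. Their
$2^m$-th powers are $U(1)$ and its inverse transpose. So every unit
vector is moved by at least $2^{-m}\delta$ by $g$ or by $g'$.

Put $P=(1+g)/2$ and $P'=(1+g')/2$. Suppose that $\|f\|=1$ and
$\|PP'f\|\geq1-\delta'$. The parallelogram law bounds $\|f-g'f\|$ and
$\|P'f-gP'f\|$ by $\sqrt{8\delta'}$. Hence
$\|f-gf\|\leq2\sqrt{8\delta'}$. It follows that $\|PP'\|\leq1-\delta'$
for some $\delta'>0$ depending only on $m$.

The average of $T(c_i)$ and $T(c_i+\varepsilon)$ is $U(c_i)PT(0)$, and
$U(c_i)$ commutes with $P$. So the product of two consecutive averages
is $PP'$, up to unitary factors on both sides. If the $a_i$ are chosen
independently and uniformly, the distribution of $T(a_1)\cdots T(a_r)$
is therefore within $(1-\delta')^{\lfloor r/2\rfloor}$ of the uniform
distribution in the $\ell^2$-norm. Once this number is less than
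$p^{-3}$, every element of the group occurs.
\end{proof}

Given a network $G$, let $G_r$ be obtained by inserting $r$ new vertices
into each edge. One edge of each new path carries the original step, and
the others carry multiplication by $2$.

\begin{Proposition}\label{subdivision}
Let $G$ be as in Proposition \ref{program} and $r$ as in Lemma
\ref{words}. Let an element $c_v\in\FF_p$ be given for each vertex $v$
of $G_r$. Then there is a set $I$ of vertices such that the form of
$G_r$ with the weights
$$
 b_{vw}=1,\qquad a_v=c_v+\varepsilon\ \mbox{ for }v\in I,\qquad
 a_v=c_v\ \mbox{ for }v\notin I
$$
has a gap.
\end{Proposition}

\begin{proof}
The set $I$ will consist of new vertices. Consider the path replacing an
edge $vw$ of $G$, and identify the spaces along it by the isometries
$\tau$. On its interior vertices the form is
$J\otimes\pair{\cdot}{\cdot}$, where $J$ is the tridiagonal matrix with
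diagonal $a_1,\dots,a_r$ and entries $1$ next to the diagonal. Let
$\Delta_{i,j}$ be the principal minor of $J$ with indices $i,\dots,j$.
By induction,
$$
 T(a_1)\cdots T(a_r)\,=\,
 \begin{pmatrix}\Delta_{1,r}&-\Delta_{1,r-1}\\
 \Delta_{2,r}&-\Delta_{2,r-1}\end{pmatrix}.
$$
If $\Delta_{1,r}\neq0$, then completing the square splits off
$J\otimes\pair{\cdot}{\cdot}$ as a summand. By Cramer's rule, it adds to
the form on $V_v\oplus V_w$ the matrix
$$
 \frac{-1}{\Delta_{1,r}}
 \begin{pmatrix}\Delta_{2,r}&(-1)^{r+1}\\
 (-1)^{r+1}&\Delta_{1,r-1}\end{pmatrix}.
$$
By Lemma \ref{words}, we can make this any symmetric matrix over $\FF_p$
with non-zero off-diagonal entries, independently for each edge of $G$.
We choose the off-diagonal entries to be the edge weights of $G$. As $G$
has no isolated vertex, we can choose the diagonal entries so that at
each vertex $v$ of $G$ they add up, together with $c_v$, to its weight
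in $G$. Then the form of $G$ is a summand of the form of $G_r$.
\end{proof}

\section{Lefschetz operators}\label{lefschetz}

We now realise the form of a network as an intersection form on a
rational variety. Put $l=5m-2$. The $l$-th power of a divisor class
raises the Hodge filtration by at least $l$. In the following theorem it
raises the filtration of the class $y$ by $l+m$.

\begin{Theorem}\label{rational}
There is a smooth projective rational variety $Y$ of dimension $6m$
whose Fr\"olicher spectral sequence degenerates at $E_1$, with a very
ample divisor $L$ of small degree and classes
$$
 y,z\in F^1H^{m+2},\quad y'\in F^{m+1}H^{m+2},\quad
 u\in F^{m+2}H^{m+4},\quad u'\in F^2H^{m+4},
$$
such that
\begin{enumerate}
\item $L^ly$ and $L^lz$ lie in $F^{6m-1}$, and $L^ly'=L^lu=L^lu'=0$;
\item $\int L^lyz$, $\int L^{l-1}yu$ and $\int L^{l-1}y'u'$ are
 non-zero.
\end{enumerate}
\end{Theorem}

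\begin{proof}
Take $G_r$ as in Proposition \ref{subdivision}, with $r=O(\log p)$ odd.
This graph is bipartite. We add an isolated vertex $o_j$, carrying
$E^m$, to each of its two classes, and call the enlarged classes
$\mathcal V_0$ and $\mathcal V_1$.
\medskip

{\em The ambient variety.}
The functions $1,x,x^2,y$ embed an elliptic curve $y^2=f(x)$ into
$\PP^3$ as an intersection of two quadrics. Both quadrics are invariant
under ${\rm diag}(1,1,1,-1)$, and this involution induces $-1$ on the
curve. The curve misses the isolated fixed point and meets the fixed
plane in finitely many points. So general translates of such curves
under the centraliser of the involution are disjoint, by a dimension
count.

Thus we can embed the $A_v$ with $v\in\mathcal V_j$ disjointly into
$(\PP^3)^m$, equivariantly for $\Gamma=\{\pm1\}^m$. Let $W_j$ be the
blow-up of their union, with exceptional divisors $\iota_v:D_v\to W_j$.
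Let $H_1,\dots,H_m$ be the hyperplane classes and $H=\sum H_i$. By Lemma
\ref{estimates} there is a small $e$ such that $M_j=eH-\sum D_v$ is very
ample on $W_j$, of small degree. We put
$$
 W\,=\,W_0\times W_1\qquad\mbox{ and }\qquad M\,=\,M_0+M_1.
$$

The normal bundle of $A_v$ is $\bigoplus_i\OO(2H_i)^{\oplus2}$. Its
first summand gives a subvariety $A_v\times\PP^1\subset D_v$, and
$\Gamma$ acts trivially on the factor $\PP^1$. On this subvariety
$-D_v=h-2H_1$, where $h$ is the class of a point of $\PP^1$. Every class
pulled back from $H^2$ of a factor of $A_v$ annihilates $V_v$. Therefore
\begin{equation}\label{restriction}
 (\iota_{v*}\alpha)|_{A_v\times\PP^1}\,=\,-\alpha h
 \qquad\mbox{ for }\alpha\in V_v.
\end{equation}

{\em The centres.}
Let $I$ be a set of vertices of $G_r$. Let $\mathcal S$ consist of the
following homomorphisms $\varphi:A_v\to A_w$: the steps attached to the
edges of $G_r$, and the zero maps $A_v\to A_{o_{1-j}}$ for
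$v\in I\cap\mathcal V_j$. The graph of $\varphi\times{\rm id}_{\PP^1}$
is a $\Gamma$-stable subvariety
$$
 A_v\times\PP^1\,\cong\,S_\varphi\,\subset\,D_v\times D_w\,\subset\,W
$$
of codimension $l+1$. Different $\varphi$ belong to different pairs
$\{v,w\}$, so the $S_\varphi$ are disjoint. Let $Y$ be the blow-up of
their union, with exceptional divisors $\iota_\varphi:D_\varphi\to Y$.

The total degree of the centres is small, even if $I$ contains all
vertices. By Lemma \ref{estimates} there is a small $\mu$,
{\em independent of $I$}, such that
$$
 L\,=\,\mu M-\sum_\varphi D_\varphi
$$
is very ample of small degree. By \eqref{blowup}, the Fr\"olicher
spectral sequence of $Y$ degenerates.

Let $\chi$ be the product of the $m$ sign characters of $\Gamma$. By
\eqref{blowup}, a product of $i\geq1$ distinct sign characters occurs in
$H^*(W_j)$ only in degrees at least $i+2$. The K\"unneth formula and
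\eqref{blowup} now show that the eigenspace $H^*(Y)_\chi$ vanishes in
degrees less than $m+2$, and that
\begin{equation}\label{eigenspace}
 H^{m+2}(Y)_\chi\,=\,\bigoplus_v\iota_{v*}V_v\ \oplus\
 \bigoplus_{\varphi\in\mathcal S}\iota_{\varphi*}V_\varphi.
\end{equation}
Here $V_\varphi=H^m(S_\varphi)_\chi$ is a copy of $V_v$, where $A_v$ is
the source of $\varphi$. The Gysin maps shift the filtration by $1$. We
write elements of \eqref{eigenspace} as pairs $(\alpha,b)$.
\medskip

{\em The intersection form.}
Put $\rho_\varphi\alpha=\alpha_v+\varphi^*\alpha_w$. By
\eqref{restriction}, the class $\sum\iota_{v*}\alpha_v$ restricts to
$-(\rho_\varphi\alpha)h$ on $S_\varphi$. We claim that
\begin{equation}\label{form}
 \int_YL^l\cdot(\alpha,b)\cdot(\tilde\alpha,\tilde b)\,=\,
 -\sum_v\kappa_v\pair{\alpha_v}{\tilde\alpha_v}
 -\sum_\varphi\Bigl(\pair{\rho_\varphi\alpha}{\tilde b_\varphi}
 +\pair{b_\varphi}{\rho_\varphi\tilde\alpha}
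 +t\pair{b_\varphi}{\tilde b_\varphi}\Bigr),
\end{equation}
where
$$
 \kappa_v\,=\,\mu^l\binom{l}{3m}M_{1-j}^{3m}\quad\mbox{ for }
 v\in\mathcal V_j,\qquad\mbox{ and }\qquad t\,=\,2l\mu-4m+4.
$$

First, $\iota_{v*}\alpha_v\cdot\iota_{w*}\tilde\alpha_w$ restricts to
zero on all centres, because $h^2=0$. So for this product we may replace
$L$ by $\mu M$ and integrate over $W$. If $v$ and $w$ lie in different
classes, the integral vanishes, since $\int_{W_0}$ is zero on
$H^*(W_0)_\chi$. If $v\neq w$ lie in the same class, then $D_v$ and
$D_w$ are disjoint. For $v=w\in\mathcal V_j$, the fibres of $D_v\to A_v$
are spaces $\PP^{2m-1}$ on which $M_j$ has degree $1$. Hence
\begin{equation}\label{diagonal}
 \int_{W_j}M_j^{2m-2}\cdot\iota_{v*}\alpha_v\cdot
 \iota_{v*}\tilde\alpha_v\,=\,-\pair{\alpha_v}{\tilde\alpha_v}.
\end{equation}
Since $l=(2m-2)+3m$, this gives the first sum in \eqref{form}.

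Next, $D_\varphi\to S_\varphi$ is a $\PP^l$-bundle on which
$L=\mu M+\zeta$. The class $(\rho_\varphi\alpha)h\tilde b_\varphi$ has
top degree on $S_\varphi$, so only $\zeta^l$ contributes to its product
with $L^l$. This gives the mixed terms.

Finally, consider the curve $\ell=\{0\}\times\PP^1\subset S_\varphi$. We
have $M\cdot\ell=2$, and the normal bundle of $S_\varphi$ has degree
$-K_W\cdot\ell-2=4m-4$ on $\ell$. So the coefficient of
$\pair{b_\varphi}{\tilde b_\varphi}$ is
$$
 -\int_{D_\varphi|_\ell}(\mu M+\zeta)^l\zeta\,=\,
 -\bigl(2l\mu-(4m-4)\bigr)\,=\,-t.
$$
This proves \eqref{form}.
\medskip

{\em The choice of $I$.}
The integer $t$ is small, hence invertible in $k$. In the coordinates
$\alpha$ and $b_\varphi+t^{-1}\rho_\varphi\alpha$, the form \eqref{form}
is the orthogonal sum of the forms $-t\pair{\cdot}{\cdot}$ on the
$V_\varphi$ and of $t^{-1}$ times
\begin{equation}\label{reduced}
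 \sum_\varphi\pair{\rho_\varphi\alpha}{\rho_\varphi\tilde\alpha}
 \,-\,t\sum_v\kappa_v\pair{\alpha_v}{\tilde\alpha_v}.
\end{equation}
We have $\rho_\varphi\alpha=\alpha_v+2^m\tau_{vw}\alpha_w$ if $\varphi$
is a step, and $\rho_\varphi\alpha=\alpha_v$ if $\varphi=0$. The
vertices $o_0$ and $o_1$ give summands of \eqref{reduced}. What remains
is $2^m$ times a form of $G_r$ with weights as in Proposition
\ref{subdivision}, for certain $c_v$ that do not depend on $I$. So we
can choose $I$ such that \eqref{reduced} has a gap.

Take $\alpha,\beta,\alpha'$ as in Definition \ref{gap}. Let $y,z,y'$ be
their images under $\alpha\mapsto(\alpha,-t^{-1}\rho\alpha)$. Then
$\int L^lyz\neq0$. Different eigenspaces of $\Gamma$ are orthogonal, so
$L^ly'=0$, and $L^ly$ and $L^lz$ annihilate $F^2H^{m+2}(Y)$. Hence these
two classes lie in $F^{6m-1}$.
\medskip

{\em The classes $u$ and $u'$.}
For $v\in\mathcal V_j$ and $\xi\in V_v$, let $u_\xi\in H^{m+4}(Y)_\chi$
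be the product of $\iota_{v*}\xi$ with the class $H$ of the other factor
$W_{1-j}$. By duality, $H^*(Y)_\chi$ vanishes in degrees greater than
$11m-2$. Thus $L^lu_\xi=0$. The class $u_\xi$ restricts to zero on every
$S_\varphi$, since $H$ annihilates $V_\varphi$. So \eqref{diagonal}
gives, as before,
$$
 \int_YL^{l-1}y\,u_\xi\,=\,
 -\mu^{l-1}\binom{l-1}{3m-1}\bigl(M_{1-j}^{3m-1}H\bigr)\,
 \pair{\alpha_v}{\xi},
$$
and similarly for $y'$ and $\alpha'$. Up to sign, the coefficient is a
small positive integer. As $\alpha\notin F^1$, there are $v$ and
$\xi\in F^mV_v$ with $\pair{\alpha_v}{\xi}\neq0$. As $\alpha'\neq0$,
there are $v'$ and $\xi'\in V_{v'}$ with
$\pair{\alpha'_{v'}}{\xi'}\neq0$. We take $u=u_\xi$ and $u'=u_{\xi'}$.
\end{proof}

\section{Linear sections of joins}\label{join}

A Lefschetz operator that is not strict for the Hodge filtration gives a
non-zero differential in the logarithmic spectral sequence of a
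$\PP^1$-bundle. In this section we pass to a complete intersection in
such a bundle. Its codimension is large enough to kill the residues, and
small enough to preserve the differential.

\begin{Theorem}\label{joins}
Let $B$ be a smooth projective variety of dimension $n\geq4$ whose
Fr\"olicher spectral sequence degenerates at $E_1$. Let $L$ be very
ample, with $H^j(B,\Omega_B^i(-eL))=0$ for all $i$, all $j<n$ and all
$e\geq1$. Assume that there are classes
$$
 \eta\in F^aH^{n-2}(B),\qquad\vartheta\in F^{n-a-m-1}H^n(B),\qquad
 \lambda\in F^{n-a}H^{n+2}(B)
$$
such that
$$
 L\eta\in F^{a+m+1},\quad L\vartheta\in F^{n-a},\quad L\lambda=0,\quad
 \int L\eta\vartheta\neq0,\quad\int\eta\lambda\neq0.
$$
Then there is a smooth projective variety $Z$ of dimension $2n-2$ and
degree at most $3^{2n-2}(L^n)^2$ for which $d_m$ is non-zero on
$E_m^{2a+1,\,2n-4-2a}$.
\end{Theorem}

\begin{proof}
Let $L_1,L_2$ be the two pull-backs of $L$ to $B\times B$. Let
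$\pi:P\to B\times B$ be the $\PP^1$-bundle whose tautological divisor
$N$ satisfies $\pi_*\OO(N)=\OO(L_1)\oplus\OO(L_2)$. It has disjoint
sections $D_1,D_2$ with $N|_{D_i}=L_i$. Put $D=D_1+D_2$. The system
$|N|$ maps $P$ onto the join of two copies of $B$. This map is an
embedding outside $D$, and on $D_i$ it is the $i$-th projection.

Let $Z$ be the intersection of three general members of $|N|$. We apply
Bertini's theorem to $P\setminus D$ and to $B$. It shows that the
successive intersections are smooth and transversal to $D$, and that
$$
 Z\cap D_1\,=\,\Sigma_1\times B,\qquad Z\cap D_2\,=\,B\times\Sigma_2,
$$
where $\Sigma_1,\Sigma_2\subset B$ are smooth linear sections of
codimension $3$. The divisor $N+L_1+L_2$ is very ample on $P$. Every
monomial of degree $2n+1$ in $N,L_1,L_2$ has intersection number $0$ or
$(L^n)^2$. This gives the bound for the degree.

We have exact sequences
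\begin{equation}\label{logforms}
 0\,\to\,\pi^*\Omega^i_{B\times B}\,\to\,\Omega^i_P(\log D)\,\to\,
 \pi^*\Omega^{i-1}_{B\times B}\,\to\,0.
\end{equation}
For $e\geq1$ we have $\pi_*\OO(-eN)=0$, and $R^1\pi_*\OO(-eN)$ is the
sum of the $\OO(-e_1L_1-e_2L_2)$ with $e_1+e_2=e$ and $e_1,e_2\geq1$. By
the K\"unneth formula, $(P,D,N)$ therefore satisfies \eqref{vanishing}.
Lemma \ref{weak} shows that $Z$ is connected, and that for all $i\leq i'$
\begin{equation}\label{iso}
 H^{2n-3}_{[i,i']}(P,D)\,\cong\,H^{2n-3}_{[i,i']}(Z,Z\cap D).
\end{equation}

Pushing \eqref{logforms} forward gives an extension of de Rham complexes
on $B\times B$. It is split locally by wedging with the logarithmic
differential of a fibre coordinate. Hence its connecting map is, up to
sign, multiplication by $L_1-L_2$. We obtain exact sequences
\begin{equation}\label{gysin}
 H^{2n-3}_{[i,i']}(P,D)\ \xrightarrow{\ {\rm res}\ }\
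 H^{2n-4}_{[i-1,i'-1]}(B\times B)\ \xrightarrow{\ L_1-L_2\ }\
 H^{2n-2}_{[i,i']}(B\times B).
\end{equation}
The residues along $D_1$ and $D_2$ are $\pm{\rm res}$.

From now on let $i=2a+1$. Since $(L_1-L_2)(\eta\boxtimes\eta)$ lies in
$F^{i+m}$, there is a class
$$
 x\,\in\,H^{2n-3}_{[i,i+m-1]}(P,D)\qquad\mbox{ with }\qquad
 {\rm res}(x)\,=\,\eta\boxtimes\eta.
$$
Let $\bar x$ be its image in $H^{2n-3}_{[i,i]}(P,D)$.

First, we show that $\bar x$ does not lift to $H^{2n-3}_{[i,i+m]}(P,D)$.
Otherwise, \eqref{gysin} would give a de Rham class
$\sigma\in\eta\boxtimes\eta+F^{2a+1}$ with
$(L_1-L_2)\sigma\in F^{2a+m+2}$. Multiplying by
$\vartheta\boxtimes\lambda\in F^{2n-2a-m-1}$ and using $F^{2n+1}=0$, we
get
$$
 0\,=\,\int(L_1-L_2)\,\sigma\cdot(\vartheta\boxtimes\lambda)
 \,=\,\int\sigma\cdot(L\vartheta\boxtimes\lambda).
$$
As $L\vartheta\boxtimes\lambda\in F^{2n-2a}$, we may replace $\sigma$ by
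$\eta\boxtimes\eta$ in the last integral. It then equals
$\pm\int L\eta\vartheta\cdot\int\eta\lambda\neq0$, a contradiction.

Next, we show that $x|_Z$ has no residues. It suffices to prove that
$\eta$ restricts to zero in $H^{n-2}_{[a,a+m-1]}(\Sigma)$ for
$\Sigma=\Sigma_1,\Sigma_2$. The dual of this space is
$H^{n-4}_{[n-a-m-2,\,n-a-3]}(\Sigma)$, and $n-4<\dim\Sigma$. By Lemma
\ref{weak} and degeneration on $B$, every element of the dual comes from
a class $\beta\in F^{n-a-m-2}H^{n-4}(B)$. Since $L^3\eta\in F^{a+m+3}$,
we get
$$
 \int_\Sigma\eta\beta\,=\,\int_BL^3\eta\beta\,=\,0,
$$
as required.

Thus $x|_Z$ is the image of a class $x_0\in H^{2n-3}_{[i,i+m-1]}(Z)$. If
the image of $x_0$ in $H^{2n-3}_{[i,i]}(Z)$ lifted to
$H^{2n-3}_{[i,i+m]}(Z)$, then $\bar x$ would lift as well, by
\eqref{iso}. So \eqref{criterion} holds for $Z$.
\end{proof}

\section{Examples of general type}\label{examples}

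It remains to apply Theorem \ref{joins} to the square of the variety $Y$
of Theorem \ref{rational}, and then to pass to a hypersurface with very
ample canonical class.

\begin{Proposition}\label{smallZ}
There is a smooth projective variety $Z$ of dimension $24m-2$ and of
small degree for which $d_m$ is non-zero on $E_m^{12m-1,\,12m-2}$.
\end{Proposition}

\begin{proof}
Let $B=Y\times Y$, polarised by $L_B=L_1+L_2$. We put
$$
 R\,=\,\sum_{i=0}^{l-1}(-1)^iL_1^{l-1-i}L_2^i,\qquad\mbox{ so that }
 \qquad L_BR\,=\,L_1^l\pm L_2^l,
$$
and consider the classes
\begin{align*}
 \eta\,&=\,R\cdot(y\boxtimes y')\,\in\,F^{6m-1}H^{12m-2}(B),\\
 \vartheta\,&=\,R\cdot(z\boxtimes u')\,\in\,F^{5m}H^{12m}(B),\\
 \lambda\,&=\,R\cdot(u\boxtimes u')\,\in\,F^{6m+1}H^{12m+2}(B).
\end{align*}
Part (1) of Theorem \ref{rational} gives
$$
 L_B\eta\,=\,L^ly\boxtimes y'\in F^{7m},\qquad
 L_B\vartheta\,=\,L^lz\boxtimes u'\in F^{6m+1},\qquad L_B\lambda\,=\,0.
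$$
For reasons of degree, only the term $\pm L_2^{l-1}$ of $R$ contributes
to $\int(L^ly\boxtimes y')\vartheta$. Likewise, only the term
$\pm lL_1^{l-1}L_2^{l-1}$ of $R^2$ contributes to $\int\eta\lambda$.
Hence
$$
 \int L_B\eta\vartheta\,=\,\pm\int L^lyz\cdot\int L^{l-1}y'u',\qquad
 \int\eta\lambda\,=\,\pm\,l\int L^{l-1}yu\cdot\int L^{l-1}y'u'.
$$
Both are non-zero by part (2). So these classes are as required in
Theorem \ref{joins}, with $\dim B=12m$ and $a=6m-1$.

By Lemma \ref{estimates}, the vanishing assumed in Theorem \ref{joins}
holds for $eL_B$, for some small $e$. As $e$ is invertible in $k$, the
conditions on $\eta,\vartheta,\lambda$ still hold for $eL_B$. Theorem
\ref{joins} now gives $Z$, and its degree is small.
\end{proof}

\begin{Theorem}\label{main}
Let $m\geq1$ and $n\geq24m-2$. There is a constant $C=C(m,n)$ such that
for $p\geq C$ there is a smooth projective variety $X$ of dimension $n$
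over $k$ with $K_X$ very ample, $K_X^n\leq(\log p)^C$, and
$$
 d_m\,:\,E_m^{12m-1,\,12m-2}\,\to\,E_m^{13m-1,\,11m-1}
$$
non-zero.
\end{Theorem}

\begin{proof}
Let $Z'$ be the product of the variety $Z$ of Proposition \ref{smallZ}
with a projective space, chosen so that $\dim Z'=n+1$. As $Z$ is a
retract of $Z'$, condition \eqref{criterion} holds for $Z'$ with
$a=12m-1$ and $j=24m-3$.

Let $H$ be very ample on $Z'$, of small degree $\delta$. Choose a small
integer $e\geq\max(n+3,\delta^{c(n+1)})$ and a smooth $X\in|eH|$. Since
$24m-3<n$, Lemmas \ref{estimates} and \ref{weak} show that
\eqref{criterion} holds for $X$. By part (2) of Lemma \ref{estimates},
the divisor $K_X=(K_{Z'}+eH)|_X$ is very ample, and
$$
 K_X^n\,\leq\,\bigl((n+2)\delta+e\bigr)^n\,e\,\delta.
$$
The right hand side is small.
\end{proof}

Taking $m=1$ and the canonical embedding, we obtain

\begin{Corollary}
For every $n\geq22$ there is a constant $C$ such that all primes $p$
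with $C\leq p\leq\exp(d^{1/C})$ are exceptional for $(n,d)$.\qed
\end{Corollary}

\begin{Question}\label{question}
Are the exceptional primes for $(n,d)$ bounded by $\exp(d^{C(n)})$? For
minimal surfaces of general type, is there a bound polynomial in $K^2$
for the characteristics in which the Fr\"olicher spectral sequence does
not degenerate, or in which the Picard scheme is not reduced?
\end{Question}

\end{document}
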